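\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\N{\mathbb N}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Q{\mathbb Q}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cN{\mathcal N}
\def\cZ{\mathcal Z}
\def\que{\mathrm{que}}
\def\ann{\mathrm{ann}}
\def\Lip{\mathrm{Lip}}
\def\eps{\epsilon}
\def\uXi{\underline\Xi}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title{A copolymer near a selective interface:\\
critical moments and the essential singularity of the free energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a directed random copolymer near an interface between two solvents. The monomer types are i.i.d.\ with all exponential moments, and the excursion length law has tail exponent $\alpha>1$. Bolthausen, den Hollander and Opoku characterized the quenched free energy $g^\que(\beta,h)$ and the critical curve $h_c^\que(\beta)$ by variational formulas. How the free energy vanishes at this curve has remained open, the best known bound being quadratic. For every $\alpha>1$ and every $\beta>0$ we prove:
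\begin{itemize}
\item[(1)] The largest order of a bounded moment of the partition sum jumps from $0$ to exactly $1/\alpha$ at the critical curve, and the value $1/\alpha$ characterizes the curve.
\item[(2)] The phase transition is of infinite order.
\item[(3)] If the excursion length law is asymptotic to a pure power, then
$g^\que(\beta,h_c^\que(\beta)-\delta)=\exp(-\delta^{-1/2+o(1)})$ as $\delta\downarrow0$.
\end{itemize}
Result (3) covers simple random walk. It establishes for the copolymer the exponent that Tang and Chat\'e, and Derrida and Retaux, predicted for disordered depinning.

\medskip\noindent
{\it AMS subject classifications.} 60K37, 82B27, 82B44.
\end{abstract}

\section{Introduction and main results}\label{S1}

Section~\ref{S1.1} sets up the model and Section~\ref{S1.2} recalls its phase diagram. The new results are in Section~\ref{S1.3}, and Section~\ref{S1.4} compares them with the literature. General references are the monograph \cite{Gi} and the survey \cite{CGT}.

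\subsection{The model}\label{S1.1}

The monomer types $\omega=(\omega_k)_{k\in\N}$ are i.i.d.\ with law $\P$, mean zero, variance one, and
\begin{equation}\label{mgf}
M(\lambda)=\log\E e^{-\lambda\omega_1}<\infty\qquad\forall\,\lambda\in\mathbb R.
\end{equation}
The copolymer makes i.i.d.\ excursions away from the interface. Each is positive or negative with probability $\frac12$. Their length has a law $\rho$ with support $p\N$, for some $p\in\N$, and
\begin{equation}\label{tail}
\lim_{m\to\infty,\ m\in p\N}\frac{\log\rho(m)}{\log m}=-\alpha\qquad\text{for some }\alpha>1.
\end{equation}
Simple random walk has $p=2$ and $\alpha=\frac32$. Conditions \eqref{mgf} and \eqref{tail} are assumed throughout.

For interaction strength $\beta>0$ and bias $h\ge0$, put
\[
S_n=-2\beta\sum_{k=1}^n(\omega_k+h),\qquad K(m)=\tfrac12\rho(m),\qquad w(i,j)=K(j-i)\big(1+e^{S_j-S_i}\big).
\]
The two terms of $w(i,j)$ are the weights of a positive and of a negative excursion from $i$ to $j$. The pinned partition sums are $Z_{i,i}=1$ and
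\[
Z_{i,j}=\sum_{r\ge1}\ \sum_{i=t_0<\dots<t_r=j}\ \prod_{l=1}^r w(t_{l-1},t_l),\qquad Z_n=Z_{0,n}.
\]

\subsection{Quenched free energy and critical curve}\label{S1.2}

The quenched excess free energy
\[
g^\que(\beta,h)=\lim_{n\to\infty,\ n\in p\N}\frac1n\log Z_n\ \ge0
\]
exists a.s.\ and in $L^1(\P)$, and is non-random, convex and non-increasing in $h$. There is a continuous curve $h_c^\que$ such that $g^\que(\beta,h)>0$ (localization) if and only if $h<h_c^\que(\beta)$; see \cite{BH,Gi}. The annealed critical curve is $h_c^\ann(\beta)=M(2\beta)/2\beta$.

The main theorem of Bolthausen, den Hollander and Opoku \cite{BHO} constructs a function $S^\que(\beta,h;g)$ as a supremum over stationary laws of word sequences. In the localized phase $g^\que$ is its zero in $g$, and $h_c^\que$ is the zero of $h\mapsto S^\que(\beta,h;0)$. They deduce that
\begin{equation}\label{strict}
h_c^\ann(\beta/\alpha)<h_c^\que(\beta)<h_c^\ann(\beta)\qquad\forall\,\beta>0.
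\end{equation}
The upper bound was obtained earlier, for regularly varying $\rho$, in \cite{To,BGLT}.

\subsection{Main results}\label{S1.3}

Define the \emph{critical moment}
\begin{equation}\label{theta}
\theta_*(\beta,h)=\sup\big\{\theta\ge0\colon \E Z_n^\theta\le1\ \ \forall\,n\in p\N\big\}
=\inf_{n,Q}\ \frac{H(Q\mid\P)}{\E_Q\log Z_n}.
\end{equation}
The infimum runs over $n\in p\N$ and over laws $Q$ of $(\omega_1,\dots,\omega_n)$ with finite relative entropy $H(Q\mid\P)$ and $\E_Q\log Z_n>0$. The two expressions agree by the Gibbs variational principle. Our first result is a new characterization of the critical curve.

\begin{theorem}\label{T1}
For every $\beta>0$,
\[
\theta_*(\beta,h)\ \begin{cases}=0&\text{if }h<h_c^\que(\beta),\\ =1/\alpha&\text{if }h=h_c^\que(\beta),\\ >1/\alpha&\text{if }h>h_c^\que(\beta).\end{cases}
\]
Moreover, $\E(\sum_nZ_n)^\theta<\infty$ for all $h\ge h_c^\que(\beta)$ and $0<\theta<1/\alpha$.
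\end{theorem}

The other two results describe the solution of the variational problem of \cite{BHO} near the critical curve.

\begin{theorem}\label{T2}
For every $\beta>0$ and $k\in\N$, $g^\que(\beta,h_c^\que(\beta)-\delta)=o(\delta^k)$ as $\delta\downarrow0$.
\end{theorem}

\begin{theorem}\label{T3}
Suppose that $m^\alpha\rho(m)$ converges along $p\N$ to a limit in $(0,\infty)$. Then, for every $\beta>0$,
\[
g^\que\big(\beta,h_c^\que(\beta)-\delta\big)=\exp\big(-\delta^{-1/2+o(1)}\big),\qquad\delta\downarrow0.
\]
\end{theorem}

By convexity, the same asymptotics hold for $-\partial_hg^\que/2\beta$, the density of monomers below the interface.

\subsection{Discussion}\label{S1.4}

\step1 For $\alpha>1$, the best previous bound on the critical behavior was the smoothing inequality $g^\que\le C\delta^2$ of Giacomin and Toninelli \cite{GT}, extended to general disorder by Caravenna and den Hollander \cite{CH}. Whether the power $2$ can be raised at all is listed as an open problem in \cite{CGT}. Berger, Giacomin and Lacoin \cite{BGL} proved that the transition is of infinite order for $\alpha=1$. Their proof uses the critical point, which is explicit in that case.

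\step2 Monthus \cite{Mo} predicted the behavior $\exp(-c/\delta)$ for the copolymer. Theorem~\ref{T3} rules this out. The behavior $\exp(-c/\sqrt\delta)$ was predicted for disordered pinning by Tang and Chat\'e \cite{TC}. Derrida and Retaux \cite{DR} supported it through the toy recursion $X_{n+1}=(X_n+X_n'-1)_+$, whose critical point had been found exactly in \cite{CEGM}. For that recursion the exponent $\frac12$ was proved by Chen, Dagard, Derrida, Hu, Lifshits and Shi \cite{CDDHLS}. The copolymer has neither a hierarchical structure nor a known critical point.

\step3 Several ideas are borrowed. The bound $\theta_*\ge1/\alpha$ in the delocalized phase is a form of the rare stretch argument of Bodineau and Giacomin \cite{BG}. The fractional moment criterion in Step 4 of Section~\ref{S3} is that of \cite{DGLT}. Critical moments were studied through stopping times and martingale inequalities, for directed polymers, by Junk \cite{Ju} and by Junk and Lacoin \cite{JL}.

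The recursion in Proposition~\ref{P:step} is a perturbed version of the evolution equation in \cite{DR}. Our analysis of it owes much to \cite{CDDHLS}. The test function $\chi_T$ below replaces a generating function used there, and Sections~\ref{S5}--\ref{S6} parallel their use of open paths. What is new is Lemma~\ref{L:summax}, which shows that the critical copolymer is sparse on large scales, and a renormalization of the non-hierarchical model that is accurate enough to retain the exponent.

\step4 We do not prove the sharper form $\exp(-(c+o(1))\delta^{-1/2})$, which was also left open for the toy recursion in \cite{CDDHLS}. Nor do we compute the slope of $h_c^\que$ at $\beta=0$, which was found in \cite{BCPSZ} when $\rho$ has finite mean. Our assumption that the support of $\rho$ is $p\N$ is the usual one, but is stronger than the assumption of infinite support in \cite{BHO}.

\subsection{Outline}

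Section~\ref{S2} collects three tools, from which Theorems~\ref{T1} and \ref{T2} follow in Section~\ref{S3}. Section~\ref{S4} renormalizes the model. Section~\ref{S5} shows that the blocks of length $n$ that matter have $(\log n)^{2+o(1)}$ monomers below the interface. Section~\ref{S6} turns this into Theorem~\ref{T3}. Two expansions are deferred to Appendices~\ref{AA} and \ref{AB}.

\section{Three tools}\label{S2}

From now on $\beta$ is fixed, and we write
\[
g=g^\que,\qquad h_c=h_c^\que(\beta),\qquad\gamma=1/\alpha,\qquad q(\theta)=\E e^{\theta S_1}.
\]
We may take $p=1$. Indeed, merge each $p$ consecutive monomers into one whose type is their average. This gives a model of the same form, with $\beta$ and $g$ multiplied by $p$, and we never use the value of the variance. In this notation \eqref{strict} says that
\begin{equation}\label{qq}
q(\gamma)<1<q(1)\qquad\text{at }h=h_c.
\end{equation}
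Note that $Z_{i,k}\ge Z_{i,j}Z_{j,k}$, and that the two factors are independent. Put $\bar Z_n=\sum_{1\le i\le j\le n}Z_{i,j}$.

\begin{lemma}\label{L:rare}
Suppose that $K(m)\ge cm^{-\alpha'}$ for all $m$. There is a $C$ such that $\P(\bar Z_n\ge u)\ge\pi>0$ implies
\[
g\ge\frac\pi n\big[\log u-\alpha'\log(n/\pi)-C\big].
\]
\end{lemma}

\begin{proof}
Cut $\N$ into blocks of length $n$. After an independent thinning, we may mark the blocks independently with probability exactly $\pi$, so that the translate of $\bar Z_n$ is at least $u$ on each marked block. Keep the paths that visit exactly the marked blocks and pass from each to the next by one positive excursion. If the next marked block is $d$ blocks ahead, this excursion has weight at least $c(2dn)^{-\alpha'}$. Since $\E\log d\le\log(1/\pi)$, the law of large numbers gives the claim.
\end{proof}

\begin{lemma}\label{L:stop}
Let $(\xi_i)$ be i.i.d., and let $\cZ_{i,j}\ge0$ be a stationary family of functions of $(\xi_{i+1},\dots,\xi_j)$ with $\cZ_{i,i}=1$ and $\cZ_{i,k}\ge\cZ_{i,j}\cZ_{j,k}$. If $\sup_n\E\cZ_{0,n}^\theta<\infty$, then $\E[\cZ_{0,\sigma}^\theta;\sigma<\infty]\le1$ for every stopping time $\sigma\ge1$.
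\end{lemma}

\begin{proof}
Put $z_n=\E\cZ_{0,n}^\theta$ and $c_j=\E[\cZ_{0,j}^\theta;\sigma=j]$. Then $z_n\ge\sum_{j\le n}c_jz_{n-j}$. For $s\in(0,1)$ the series $\sum z_ns^n$ is finite and positive, so $\sum c_js^j\le1$. Let $s\uparrow1$.
\end{proof}

The third tool says that, above the critical moment, a sum of partition sums is comparable to its largest term.

\begin{lemma}\label{L:summax}
Let $\theta>\theta_*$ and $0<r<1$. There is a $C$, independent of $N$, with the following property. Let $U_0,\dots,U_N\ge0$ have finite moments of all orders. Suppose that $U_j$ is a function of $(\omega_i)_{i\le j}$ and that $U_k\ge U_jZ_{j,k}^\theta$ for $j<k$. Then
\[
\E\Big(\sum_jU_j\Big)^r\le C\,\E\max_jU_j^r.
\]
The same holds if $U_j$ is a function of $(\omega_i)_{i>j}$ and $U_j\ge Z_{j,k}^\theta U_k$ for $j<k$.
\end{lemma}

\begin{proof}
We treat the first case; the second follows by reversing time. Choose $m$ and $R$ such that $\lambda=\E[Z_m^\theta\wedge R]>1$. It suffices to sum over one residue class modulo $m$. Call the terms of this class $u_0,\dots,u_J$. Then $u_{j+1}\ge u_j\xi_{j+1}$, where $\xi_{j+1}\in[0,R]$ has mean $\lambda$ and is independent of the past. Put $T=\sum_{j<J}u_j$ and $u^*=\max_ju_j$. The martingale sum $\mathcal M=\sum_{j<J}u_j(\lambda-\xi_{j+1})$ and its predictable quadratic variation satisfy
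\[
\mathcal M\ge(\lambda-1)T-u^*,\qquad\langle\mathcal M\rangle\le R^2\,Tu^*.
\]
For square integrable martingales started at $0$ and $0<r\le2$, one has $\E|\mathcal M|^r\le C_r\E\langle\mathcal M\rangle^{r/2}$ \cite[Section 20]{Bu}. With Cauchy--Schwarz this gives
\[
\E T^r\le C\,\E(u^*)^r+C\big(\E T^r\,\E(u^*)^r\big)^{1/2}.
\]
Since $\E T^r<\infty$, the claim follows.
\end{proof}

\section{Proof of Theorems~\ref{T1} and \ref{T2}}\label{S3}

\step1 If $h<h_c$, then $\E\log Z_n>0$ for some $n$, so $\theta_*=0$ by Jensen's inequality.

Next suppose that $\E Z_m^\gamma>1$ for some $m$. Let $Q$ have density proportional to $Z_m^\gamma$, and put $x=\E_Q\log Z_m$ and $H=H(Q\mid\P)$. Then $H=\gamma x-\log\E Z_m^\gamma$, so $x>\alpha H$. The law of large numbers under $Q^{\otimes j}$ gives $\P(Z_{jm}\ge e^{jx-o(j)})\ge e^{-jH-o(j)}$. Lemma~\ref{L:rare}, with $\alpha'>\alpha$ close to $\alpha$ and $j$ large, yields $g>0$. Hence $\theta_*\ge\gamma$ for $h\ge h_c$.

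If $h>h_c$, then $h\ge h_c^\que(t\beta)$ for some $t>1$. By Jensen's inequality $Z_n(\beta,h)^t\le Z_n(t\beta,h)$, so $\theta_*(\beta,h)\ge t\gamma>\gamma$.

\step2 Take $h=h_c$ for the rest of this section. Since $\E Z_n^\theta\ge K(n)^\theta q(\theta)^n$, we have $q(\theta_*)\le1$. By \eqref{qq} and strict convexity, $\theta_*<1$ and $q(\theta)<1$ for $0<\theta<\theta_*$.

Lemma~\ref{L:stop} gives $\P(\sup_nZ_n>u)\le u^{-\theta_*}$. Let $0<\theta<\theta_*<\theta'\le1$. Lemma~\ref{L:summax} with $U_j=Z_j^{\theta'}$ shows that
\[
\E\Big(\sum_nZ_n^{\theta'}\Big)^{\theta/\theta'}\le C\,\E\sup_nZ_n^\theta<\infty.
\]
The case $\theta'=1$, together with monotonicity in $h$, proves the last claim of Theorem~\ref{T1}. By H\"older's inequality,
\begin{equation}\label{subpoly}
\sum_{n\le N}\E Z_n^\theta\le CN^\eps,\qquad\eps=1-\theta/\theta'.
\end{equation}
We can make $\eps$ as small as we like by taking $\theta$ and $\theta'$ close to $\theta_*$.

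\step3 Lowering $h$ by $\delta$ replaces $w$ by $w+V$, where
\[
V(i,j)=K(j-i)\,e^{S_j-S_i}\big(e^{2\beta\delta(j-i)}-1\big).
\]
Since $q(\theta)<1$, we have $\sum_m\E V(0,m)^\theta\le C\delta^\theta$ for small $\delta$. The new partition sums are the entries of the matrix $\sum_{k\ge0}Z(VZ)^k$. In each term the factors involve disjoint stretches of $\omega$.

For $s\ge0$ put $A(s)=\sum_ne^{-sn}\E Z_n^\theta$. By subadditivity of $x\mapsto x^\theta$, the corresponding series at $h_c-\delta$ is at most $\sum_kA(s)^{k+1}(C\delta^\theta)^k$. Hence, by Jensen's inequality,
\begin{equation}\label{pert}
C\delta^\theta A(s)<1\quad\Longrightarrow\quad g(h_c-\delta)\le s/\theta.
\end{equation}
By \eqref{subpoly}, $A(s)\le Cs^{-\eps}$ for $0<s\le1$. Thus $g(h_c-\delta)\le C\delta^{\theta/\eps}$, which proves Theorem~\ref{T2}.

\step4 It remains to exclude $\theta_*>\gamma$. In that case we can choose $\xi\in(0,1)$ and $\theta,\theta'$ such that $\alpha\theta>1+\xi$ and $\eps<\xi$. Then $w_j=\E w(0,j)^\theta\le Cj^{-1-\xi}$. Put $z_n=\E Z_n^\theta$. Decomposing according to the excursion that covers monomer $k+1$, we get
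\[
z_n\le\sum_{i\le k<j\le n}z_i\,w_{j-i}\,z_{n-j},\qquad n>k.
\]
Let $r_k=\sum_{i\le k}z_i\sum_{j>k-i}w_j$. By \eqref{subpoly}, $N^{-1}\sum_{k\le N}r_k\le CN^{\eps-\xi}\to0$, so $r_k<1$ for some $k$. Summing over $n$ gives $A(0)\le(1-r_k)^{-1}\sum_{n\le k}z_n<\infty$. Now \eqref{pert} with $s=0$ yields $g(h_c-\delta)=0$ for small $\delta>0$, a contradiction. \qed

\section{Renormalization of blocks}\label{S4}

In the rest of the paper $K(m)\sim\kappa m^{-\alpha}$. Using \eqref{qq}, fix $\eta\in(\gamma,1)$ such that $(\alpha\eta)^2<2$ and $q(\eta)<1$ at $h=h_c$. Put $\zeta=\eta-\gamma$.

Constants $c,C$ depend only on the model, $\beta$ and $\eta$. Constants $c_L,C_L$ may also depend on the renormalization factor $L$. Constants $c',C'$ may depend on all the parameters fixed in Section~\ref{S4.4}, but not on the scale or on $h$.

\subsection{Block variables}\label{S4.1}

For the block $(0,n]$ define
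\[
Y_n=\kappa n^{-\alpha}\bar Z_n,\qquad
\hat Y_n=\kappa n^{-\alpha}\sum_{1\le i\le j\le n}\ell(i)\,Z_{i,j}\,r(j)+e^{S_n},
\]
where
\[
\ell(i)=\Big(\frac ni\Big)^{\alpha/2}\big(1+e^{S_i}\big),\qquad
r(j)=\Big(\frac n{n+1-j}\Big)^{\alpha/2}\big(1+e^{S_n-S_j}\big).
\]
Other blocks are handled by translation. Disjoint blocks give independent variables.

The variable $Y_n$ is the total weight of the \emph{paths} in the block: sequences $t_0<\dots<t_r$, $r\ge0$, with a sign for each excursion. The variable $\hat Y_n\ge Y_n$ is the total weight of the \emph{extended paths}. These also carry a sign for the piece before $t_0$ and for the piece after $t_r$, and there is one extra extended path that is negative throughout. Given a path or extended path in a longer interval, call a block \emph{active} if it contains one of the $t_i$ or lies inside a negative piece.

Suppose that an excursion joins two blocks, and that its end points are at distances $u,u'\ge1$ from the outside of their blocks, measured along the excursion. Its length $m$ is at least $\sqrt{uu'}$, so
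\begin{equation}\label{short}
K(m)\le C\kappa n^{-\alpha}(n/u)^{\alpha/2}(n/u')^{\alpha/2}.
\end{equation}
Thus a path splits into one extended path per active block, at the cost of a factor $C$ per active block. It follows that $\kappa n^{-\alpha}Z_{1,Nn}\le\prod_{b=1}^N(1+C\hat Y_{(b)})$, where $\hat Y_{(b)}$ belongs to the $b$-th block. Hence
\begin{equation}\label{gup}
g\le n^{-1}\,\E\log(1+C\hat Y_n).
\end{equation}
We also need a precise estimate. If $n\ge n(L)$, $1\le d\le2L$ and $(d-1)n<m\le(d+3)n$, then
\begin{equation}\label{long}
K(m)\ge\kappa(dn)^{-\alpha}e^{-C/d},\qquad\text{and}\qquad K(m)\le\kappa(dn)^{-\alpha}e^{C/d}\ \text{ if }d\ge2.
\end{equation}

We follow the law of $\log Y$ tilted by $Y^\gamma$, with small values of $Y$ suppressed. To do so, let
\[
\psi(y)=(1+y^\eta)^{\gamma/\eta}-1.
\]
The following properties are elementary. We have $c(y^\eta\wedge y^\gamma)\le\psi(y)\le y^\eta\wedge y^\gamma$ and $\psi(y)\ge y^\gamma-1$. The ratio $\psi(y)/y^\gamma$ increases. The ratio $\psi(y)/y^\eta$ decreases, and its logarithm has derivative at most $-c$ with respect to $\log y$ on $[1,\infty)$. Finally, for $L\ge2$,
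\begin{equation}\label{psi}
c\,(1\wedge y^\eta)\le\psi(y)-L\psi(L^{-\alpha}y)\le L\,(1\wedge y^\eta).
\end{equation}

Put $X(y)=x_0+\log_+y$, with $x_0\ge1$ a large constant. Let $\cF$ be the class of positive non-decreasing functions $f$ on $[x_0,\infty)$ for which $f(x)/x^3$ is non-increasing. For $f\in\cF$ define
\[
\phi_f(y)=\psi(y)f(X(y)),\qquad\Gamma_f(y)=\phi_f(y)/y^\eta\asymp(1\vee y)^{-\zeta}f(X(y)).
\]
Then $\phi_f$ is non-decreasing and, if $x_0$ is large enough, $\Gamma_f$ is non-increasing. With $Y=Y_n$ and $X=X(Y)$, set
\[
\mu(f)=\E\phi_f(Y),\qquad\hat\mu(f)=\E\big[\hat Y^\eta\,\Gamma_f(Y)\big]\ge\mu(f),
\]
\[
m_j=\mu(x^j),\qquad\hat m_j=\hat\mu(x^j),\qquad v=\E[1\wedge Y^\eta]\le Cm_0.
\]
We view $\mu$ as a finite measure on $[x_0,\infty)$. Since $\log(1+C\hat Y)\le C\psi(\hat Y)\le C\hat Y^\eta\Gamma_1(Y)$, inequality \eqref{gup} gives
\begin{equation}\label{gup2}
g\le C\hat m_0/n.
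\end{equation}

\subsection{Long blocks on the critical curve}

\begin{lemma}\label{L:init}
At $h=h_c$:
\begin{itemize}
\item[\rm(i)] $\sup_n\E[Y_n^\gamma(1+\log_+Y_n)]<\infty$, so $m_1\le C$ for all $n$;
\item[\rm(ii)] $\E Y_n^\gamma\to0$, so $m_0\to0$ as $n\to\infty$;
\item[\rm(iii)] $\liminf_{n\to\infty}\hat m_0=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $Y_{(b)}$ belong to the $b$-th block of length $n$, and put
\[
\cZ_{b,b'}=\sum_{r}\ \sum_{b=b_0<\dots<b_r=b'}\ \prod_{i=1}^rc\,(b_i-b_{i-1})^{-\alpha}\,Y_{(b_i)}.
\]
If $c$ is small, then $Z_{(b+1)n}\ge cn^{-\alpha}\cZ_{0,b}$. So Lemma~\ref{L:stop} applies to $\cZ$ with $\theta=\gamma$. The choice $\sigma=1$ gives $\E Y^\gamma\le C$.

Now take $\sigma=\min\{b\colon Y_{(b)}>tb^\alpha\}$. For a large constant $t$ we have $\P(\sigma<\infty)\le t^{-\gamma}\E Y^\gamma\le\frac12$. Using $\cZ_{0,b}\ge cb^{-\alpha}Y_{(b)}$, we obtain
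\[
C\ge\sum_bb^{-1}\,\E[Y^\gamma;Y>tb^\alpha]\ge\gamma\,\E[Y^\gamma\log_+(Y/t)].
\]

(ii) The sums $W_n=\sum_{j\le n}Z_j$ satisfy $W_{2n}\ge W_n(1+cY_{(2)})$. They converge a.s.\ by Theorem~\ref{T1}. Hence $Y_n\to0$ in probability, and (i) provides uniform integrability.

(iii) Put $s=\eta/\gamma$, $\sigma=s\alpha/2$ and $q=q(\eta)<1$. Jensen's inequality for the weights $Z_{i,j}/\bar Z_n$ gives
\[
\hat m_0\le\E\Big(\kappa n^{-\alpha}\sum_{i\le j}\ell(i)^sZ_{i,j}\,r(j)^s\Big)^\gamma+q^n.
\]
Fix $N$. For $0\le u<N$ and $1\le n\le2N$ let
\[
G_{u,n}=N^{-\alpha}\sum_{u<i\le j\le u+n}\Big(\frac N{i-u}\Big)^\sigma Z_{i,j}\Big(\frac N{u+n+1-j}\Big)^\sigma.
\]
The moment $H(n)=\E G_{u,n}^\gamma$ does not depend on $u$. Separate the terms with a negative first or last piece according to the lengths of these pieces. By subadditivity and independence, for $N<n\le2N$,
\[
\hat m_0\le C\sum_{d=0}^{n-1}(d+1)q^dH(n-d)+q^n.
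\]
It therefore suffices to show that $N^{-1}\sum_{n\le2N}H(n)\to0$.

Since $\sigma\eta=(\alpha\eta)^2/2<1$, the average of $G_{u,n}^\eta$ over $(u,n)$ is at most $CN^{-\alpha\eta}\sum_{1\le i\le j\le3N}Z_{i,j}^\eta$. By Jensen's inequality,
\[
\frac1N\sum_{n\le2N}H(n)\le\frac CN\,\E\Big(\sum_{1\le i\le j\le3N}Z_{i,j}^\eta\Big)^{\gamma/\eta}.
\]
By Theorem~\ref{T1}, $\eta>\theta_*$. Apply Lemma~\ref{L:summax} first to $U_i=\sum_jZ_{i,j}^\eta$ and then, using $\max_i\sum_j\le\sum_j\max_i$, to $U_j=\max_iZ_{i,j}^\eta$. The last display is then at most $CN^{-1}\E\max Z_{i,j}^\gamma\le C\,\E Y_{3N}^\gamma$, which tends to zero by (ii).
\end{proof}

\subsection{One renormalization step}

Let $L$ be large and $n\ge n(L)$. A superscript $+$ refers to blocks of length $Ln$. Put
\[
\tau=\log L,\qquad a=2\tau m_0,\qquad D=2m_1-\alpha,\qquad\cE=\hat m_0+C_L(v+\hat m_0^2),
\]
where the constant in $\cE$ is taken large enough for all the estimates below.

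\begin{proposition}\label{P:step}
Suppose that $\hat m_0\le1$, and let $f\in\cF$.
\begin{itemize}
\item[\rm(i)] $\hat\mu^+(f)\le C\mu(f)+(CL^{\alpha\eta/2-1}+C_L\hat m_0)\,\hat\mu(f)$.
\item[\rm(ii)] $m_0^+\le(1+a/2)m_0+C\cE\hat m_0-cv$.
\item[\rm(iii)] If $f$ is smooth and convex and $f(x)/x$ is non-decreasing, then
\[
\mu^+(f)=\mu(f)-\alpha\tau\mu(f')+\tau\iint f(x+y)\,\mu(dx)\mu(dy)+R(f)
\]
with $R(f)\ge-C\cE\,(\mu(f)+f(x_0))-C_Lm_0\mu(f')$. If moreover $f''$ is non-decreasing, then $R(f)\le C\cE\,(\hat\mu(f)+f(x_0))+C_L\mu(f'')$.
\end{itemize}
\end{proposition}

The proof is in Appendix~\ref{AA}. In (iii), the drift comes from paths that use one subblock and the convolution from paths that use two. The convolution has a factor $\tau$ that the error terms of the same order lack, which is why we take $L$ large.

We need three special cases, in each of which we assume $\hat m_1\le C$. The choice $f(x)=x$ gives
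\begin{equation}\label{recD}
|D^+-(1+a)D|\le C\cE.
\end{equation}
Next suppose that $D\ge-\frac12$. By log-convexity of moments, $m_1m_2\le m_0m_3$ and
\begin{equation}\label{holder}
m_1^3\le m_0^2\,m_3.
\end{equation}
Hence the choice $f(x)=x^3$ gives
\begin{equation}\label{rec3}
m_3^+\le\big(1+a+Ca\max(D,0)\big)m_3+C\cE\hat m_3.
\end{equation}

The third choice is the convex function $\chi_T(x)=x^3/(T+x)^2$, $T\ge1$. It satisfies
\begin{equation}\label{chi}
\chi_T(x+y)\ge\chi_T(x)+\chi_T(y)+y\chi_T'(x)+x\chi_T'(y)-\frac CT\big[y\chi_T(x)+x\chi_T(y)\big].
\end{equation}
To see this, scale to $T=1$ and let $y\le x$. The function $x^3$ gives equality with $C=0$. So for $x\le1$ the defect is $O(x^3y)$ by Taylor's formula. For $x\ge1$, convexity bounds the defect by $\chi_1(y)+x\chi_1'(y)\le4xy$.

Since $x$ and $\chi_T(x)/x$ both increase, Chebyshev's association inequality gives $\mu(\chi_T')\le3\mu(\chi_T/x)\le3m_0\mu(\chi_T)/m_1$. For $|D|\le\frac12$, Jensen's inequality gives
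\begin{equation}\label{chilow}
\mu(\chi_T)\ge m_0\,\chi_T(m_1/m_0)\ge c\max\big\{\chi_T(x_0),(1+Tm_0)^{-2}\big\}.
\end{equation}
Inserting these bounds and \eqref{chi} into (iii), we find for $|D|\le\frac12$ that
\begin{equation}\label{recchi}
\mu^+(\chi_T)\ge\big(1+a-Ca|D|-C\cE-C\tau/T\big)\,\mu(\chi_T).
\end{equation}

\subsection{The flow}\label{S4.4}

Fix a small $\eps>0$. We then choose, in this order and each depending on the previous ones: $L$ with $\tau\ge\eps^{-3}$, a small $\eps_0$, a much smaller $\eps_1$, and a large $n_0$. In particular, $C_L\eps_0\le\eps^2$ for each constant $C_L$ that occurs.

An index or argument $k$ refers to blocks of length $n_k=n_0L^k$. Put
\[
\Sigma(k_1,k_2)=\sum_{k_1\le k<k_2}a_k,\qquad\Sigma_k=\Sigma(0,k).
\]
Call the range $[k_1,k_2)$ \emph{good} if $\hat m_0(k)\le\eps_0$ throughout it. In a good range, Proposition~\ref{P:step}(i) becomes
\begin{equation}\label{hat}
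\hat\mu_{k+1}(f)\le C\mu_k(f)+\tfrac12\hat\mu_k(f).
\end{equation}

\begin{lemma}\label{L:sum}
Let $[k_1,k_2)$ be good, and write $\Sigma=\Sigma(k_1,k_2)$. Then
\begin{equation}\label{sums}
\sum_{k=k_1}^{k_2}\hat m_0(k)\le2\hat m_0(k_1)+C\Sigma/\tau,\qquad\sum_{k=k_1}^{k_2-1}\cE_k\le\eps^2(1+\Sigma).
\end{equation}
If $\mu_{k+1}(f)\le(1+b_k)\mu_k(f)+C\cE_k\hat\mu_k(f)$ in this range, with $b_k\ge0$, then
\begin{equation}\label{growth}
\hat\mu_{k_2}(f)\le C\hat\mu_{k_1}(f)\exp\Big(\sum b_k+\eps\Sigma\Big).
\end{equation}
In particular, $\hat m_0(k_2)\le C\hat m_0(k_1)e^\Sigma$.
\end{lemma}

\begin{proof}
Summing \eqref{hat} gives the first bound in \eqref{sums}. Summing Proposition~\ref{P:step}(ii) gives $c\sum v_k\le m_0(k_1)+C_L\eps_0\sum\hat m_0(k)$. Hence $\sum\cE_k\le C\Sigma/\tau+C_L\eps_0$, which implies the second bound.

For \eqref{growth}, let $u_k$ be the maximum of $\hat\mu_{k_1}(f)$ and $\mu_{k_1}(f),\dots,\mu_k(f)$. By \eqref{hat}, $\hat\mu_k(f)\le Cu_k$. So $u_{k+1}\le(1+b_k+C\cE_k)u_k$, and we use \eqref{sums}. The last claim is the case $f=1$, $b_k=a_k/2$.
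\end{proof}

We now choose $n_0$. At $h=h_c$, Lemma~\ref{L:init} provides an arbitrarily large $n$ at which $\hat m_0\le\eps_0$, and beyond which $m_0$ is as small as we wish. By \eqref{hat}, $\hat m_0$ stays below $\eps_0$ along the lengths $nL^k$ and tends to zero, while $\limsup\hat m_1\le C$. Taking for $n_0$ a late term of this sequence, we get
\begin{equation}\label{start}
\hat m_0(k)<\eps_1,\qquad\hat m_1(k)<C\qquad\forall\,k\ge0,\quad h=h_c.
\end{equation}
At a fixed scale, all these moments are continuous in $h$. Note also that, by \eqref{hat}, $\hat m_1$ stays bounded by a constant $C$ along a good range if it starts so and $m_1\le\alpha$ in the range.

The next lemma is our substitute for an explicit critical point.

\begin{lemma}\label{L:crit}
At $h=h_c$, $|D_k|\le\eps/2$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Suppose that $\pm D_{k_1}>\eps/2$. By \eqref{recD}, \eqref{sums} and induction,
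\begin{equation}\label{unstable}
\pm D_k\ge\tfrac14\eps+\tfrac18\eps\,\Sigma(k_1,k)
\end{equation}
as long as $[k_1,k)$ is good and $\hat m_1\le C$ in it.

Consider the sign $+$. By \eqref{start}, \eqref{unstable} holds for all $k\ge k_1$ and $D_k\le C$. So $\sum a_k<\infty$. Then $m_3(k)$ is bounded by \eqref{rec3} and \eqref{growth}. By \eqref{holder}, $a_k$ is bounded away from zero, a contradiction.

Consider the sign $-$. The inequality $D_{k_1}<-\eps/2$ and the bounds \eqref{start} at scale $k_1$ persist for some $h<h_c$. For this $h$, \eqref{unstable} and $D_k\ge-\alpha$ give $\Sigma(k_1,k)\le8\alpha/\eps$. Hence $\hat m_0(k)\le C\eps_1e^{8\alpha/\eps}\le\eps_0$ by Lemma~\ref{L:sum}. By induction the range $[k_1,\infty)$ is good, and \eqref{gup2} gives $g(h)=0$. This contradicts $h<h_c$.
\end{proof}

Choose $\delta_0>0$ such that the bounds \eqref{start} at $k=0$ hold for $h\in[h_c-\delta_0,h_c]$. Call $(k,h)$ \emph{admissible} if $h$ is in this interval and $D_l(h)\le\eps$ for all $l\le k$. By Lemma~\ref{L:crit}, $(k,h_c)$ is admissible for every $k$.

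\begin{proposition}\label{P:flow}
Let $(k,h)$ be admissible. Then $|D_l|\le\eps$, $\hat m_0(l)\le\eps_0$ and $\hat m_1(l)\le C$ for all $l\le k$. Moreover,
\[
c'k^{2-C\eps}\le e^{\Sigma_k}\le C'(k+1)^{2+C\eps},\qquad m_3(k)\le C'(k+1)^{2+C\eps}.
\]
\end{proposition}

\begin{proof}
Since $m_1$ is non-increasing in $h$, we have $D_l(h)\ge D_l(h_c)\ge-\eps/2$.

\step1 Suppose that $[0,k_2)$ is good, with $k_1<k_2\le k$. Iterate \eqref{recchi} from $k_1$ to $k_2$, with $T$ a large constant times $\tau(k_2-k_1)$. By \eqref{sums}, the product of the factors is at least $c\,e^{(1-C\eps)\Sigma(k_1,k_2)}$. We have $\mu_{k_2}(\chi_T)\le m_1(k_2)\le C$, and \eqref{chilow} bounds $\mu_{k_1}(\chi_T)$ from below. Therefore
\begin{equation}\label{quad}
e^{(1-C\eps)\Sigma(k_1,k_2)}\le C\big(1+(k_2-k_1)a_{k_1}\big)^2.
\end{equation}

\step2 Suppose that $k_2\le k$ is the first scale with $\hat m_0>\eps_0$. Let $k_1<k_2$ be the last scale before it with $\hat m_0\le\eps_1$, and write $\Sigma=\Sigma(k_1,k_2)$. By \eqref{sums}, $(k_2-k_1)\eps_1\le2\eps_1+C\Sigma/\tau$. Since $a_{k_1}\le2\tau\eps_1$, we get $(k_2-k_1)a_{k_1}\le C(1+\Sigma)$. Now \eqref{quad} forces $\Sigma\le C$. Thus $\hat m_0(k_2)\le C\eps_1<\eps_0$, a contradiction. This proves the bound on $\hat m_0$, and the bound on $\hat m_1$ follows from \eqref{hat}.

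\step3 The upper bound on $e^{\Sigma_k}$ is \eqref{quad} with $k_1=0$. By \eqref{rec3} and \eqref{growth}, $m_3(l)\le C'e^{2\lambda\Sigma_l}$ for $l\le k$, with $\lambda=\frac12+C\eps$. This gives the bound on $m_3$. By \eqref{holder} it also gives $a_l\ge c'e^{-\lambda\Sigma_l}$. Hence $e^{\lambda\Sigma_{l+1}}-e^{\lambda\Sigma_l}\ge c'$, and summing over $l<k$ proves the lower bound.
\end{proof}

\section{The number of monomers below the interface}\label{S5}

Let $I=(0,n_k]$ and $Y=Y_{n_k}$. Let $\cN$ be the weighted average, over the paths in $I$, of the number of monomers in negative excursions. Then
\begin{equation}\label{deriv}
\partial_h\log Y=-2\beta\cN,\qquad Y(h-\delta)\ge Y(h)\,e^{2\beta\delta\cN},
\end{equation}
where the second relation is Jensen's inequality.

\begin{proposition}\label{P:N}
There is a constant $C_1$ such that, with $\eps'=C_1\eps$,
\begin{align}
\E\big[\cN\psi(Y)X^{1-\eps'}\big]&\le C'(k+1)^{2+C\eps}&&\text{if $(k,h)$ is admissible},\label{Nup}\\
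\E\big[\cN\psi(Y)X^{1+\eps'};Y\ge1\big]&\ge c'k^{2-C\eps}&&\text{if $h=h_c$ and $k\ge1$}.\label{Nlow}
\end{align}
\end{proposition}

The idea is to follow one monomer through the scales. The logarithm of the weight of the paths that put it below the interface behaves like a walk with independent increments. Under the tilt this walk has almost no drift, because $D\approx0$, and its total mass grows like $e^{\Sigma_k}$.

\subsection{A marked monomer}

Fix a monomer $o\in I$. For $0\le l\le k$, cut $I$ into blocks of length $n_l$. Let $J_l$ be the union of the block containing $o$ and its (at most two) neighbors in $I$. Thus $J_0\subset\dots\subset J_k=I$.

Let $U_l$ be the total weight of the paths in $J_l$, normalized by $\kappa n_l^{-\alpha}$. Let $V_l$ be the weight of those paths in which $o$ is negative. Then $U_k=Y$ and $\cN=\sum_oV_k/Y$.

Call a side of $J_l$ \emph{open} if $J_l$ does not reach the end of $I$ on that side. Define $\hat U_l$ and $\hat V_l$ by means of extended paths, with the following changes. On an open side, an end point at distance $u$ from the outside of $J_l$ gets the factor $1\vee(n_l/2u)^{\alpha/2}$, and the outer piece may have either sign, as before. On a side that is not open there is no factor and no negative outer piece. The all-negative path is included only if both sides are open. In particular, $\hat U_k=U_k$ and $\hat V_k=V_k$.

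The set $J_{l+1}\setminus J_l$ consists of $L_-$ blocks of length $n_l$ on the left and $L_+$ on the right. We have $L_\pm\le2L$, and $L_\pm\ge L-1$ on each open side of $J_{l+1}$. Denote the variables of such a block $b$ by $Y_b,\hat Y_b$, and let $d=d_b\ge1$ be its rank counted outward from $J_l$. Call $b$ \emph{regular} if $2\le d\le L/3$. Put $R_b=1$ if $d=1$, and $R_b=(2L/(L_\pm+1-d))^{\alpha/2}$ if $d>L/3$. Define
\[
\uXi_{\{b\}}=e^{-C/d}d^{-\alpha}Y_b,\qquad
\Xi_{\{b\}}=\begin{cases}e^{C/d}d^{-\alpha}Y_b&\text{if $b$ is regular},\\ Cd^{-\alpha}R_b\hat Y_b&\text{otherwise}.\end{cases}
\]
For a set $B$ of at least two blocks, put $\uXi_B=c_L\prod_{b\in B}Y_b$ and $\Xi_B=C_L\prod_{b\in B}\hat Y_b$. Finally, let
\[
\uXi=1+\sum_{B\ne\emptyset}\uXi_B\ \le\ \Xi=1+\sum_{B\ne\emptyset}\Xi_B.
\]
The pair $(\uXi,\Xi)$ is independent of the monomers in $J_l$.

Sort the paths in $J_{l+1}$ by their set $B$ of active blocks outside $J_l$, and use \eqref{short} and \eqref{long}. An end point in $J_l$, or in a block with $d\le L/3$, gets the factor $1$ from the corresponding side of $J_{l+1}$. A negative excursion from $J_l$ to a block with $d\ge2$ makes at least two blocks active. We obtain
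\begin{align}
V_{l+1}&\ge L^{-\alpha}\uXi\,V_l,&\hat V_{l+1}&\le L^{-\alpha}\Xi\,\hat V_l,\label{Vrec}\\
U_{l+1}&\ge L^{-\alpha}\uXi\,U_l+c_L(\uXi-1),&\hat U_{l+1}&\le L^{-\alpha}\Xi\,(\hat U_l+C_L).\label{Urec}
\end{align}
The additional terms in \eqref{Urec} come from the paths for which $J_l$ is not active.

Define two measures on $[0,\infty)$ by
\[
\overline\lambda(f)=\E\big[(\Xi/\uXi)^\eta\,\uXi^\gamma f(\log\uXi)\big],\qquad
\underline\lambda(f)=\E\big[(\uXi/\Xi)\,\uXi^\gamma f(\log\uXi)\big]\le\overline\lambda(f)\quad(f\ge0).
\]
In the next lemma, which is proved in Appendix~\ref{AB}, $\mu$ and $\cE$ refer to scale $l$.

\begin{lemma}\label{L:attach}
Suppose that $\hat m_0\le\eps_0$ and $\hat m_1\le C$. Let $f\ge0$ be non-decreasing and Lipschitz.
\begin{itemize}
\item[\rm(i)] If $e^{-\zeta y}f(y)$ is non-increasing, then $\overline\lambda(f)\le(1+C\cE)f(0)+2\tau\mu(f)+C\,\Lip(f)$.
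\item[\rm(ii)] If $L_\pm\ge L/4$, then $\underline\lambda(f)\ge(1-C\cE)f(0)+2\tau\mu(f)-C\,\Lip(f)$.
\end{itemize}
\end{lemma}

Below, $x_1\ge2\alpha\tau+1/\zeta$ is a large constant depending only on $L$.

\subsection{Proof of the upper bound}

Put $s=1-\eps'$, and let $G(u)=(1\vee u)^{-\zeta}(x_1+\log_+u)^s$. This function is non-increasing. We claim that, for all $u>0$,
\begin{equation}\label{super}
L^{1-\alpha\eta}\,\E\Big[\Xi^\eta\,G\big(L^{-\alpha}\uXi u+c_L(\uXi-1)\big)\Big]\le(1+a+C\eps a+C\cE)\,G(u).
\end{equation}

\step1 Let $u\ge1$ and $z=x_1+\log u$. Drop the term $c_L(\uXi-1)$, and note that $G(t)\le t^{-\zeta}(x_1+\log t)^s$ for $t\ge L^{-\alpha}$. The left-hand side of \eqref{super} is then at most $u^{-\zeta}\overline\lambda(f)$, where $f(y)=(z-\alpha\tau+y)^s$. We have $f(0)\le z^s-s\alpha\tau z^{s-1}$ and $\Lip(f)\le2z^{s-1}$. Concavity gives, for $x\ge0$,
\[
f(x)\le(z+x)^s\le z^s+sz^{s-1}x-c\eps'z^{s-1}(x-z).
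\]
Lemma~\ref{L:attach}(i) therefore yields
\[
\overline\lambda(f)\le z^s\big(1+a+c\eps'a+C\cE\big)+z^{s-1}\big(s\tau D-2c\eps'\tau m_1+C\big).
\]
The last bracket is negative if $C_1$ is large, because $|D|\le\eps$ and $\tau\ge\eps^{-3}$.

\step2 Let $u\le1$, so that $G(u)=x_1^s$. Use $\Xi^\eta\le1+\sum\Xi_B^\eta$. The first term contributes at most $L^{1-\alpha\eta}x_1^s\le\frac12x_1^s$. For $B\ne\emptyset$, either $Y_b\le1$ for all $b\in B$, or $\uXi-1\ge c_L\prod_{b\in B}(1\vee Y_b)$. In both cases
\[
G\big(c_L(\uXi-1)\big)\le C_L\prod_{b\in B}(1\vee Y_b)^{-\zeta}\Big(x_1^s+\sum_{b\in B}X(Y_b)\Big).
\]
These terms contribute at most $C_L(x_1^s\hat m_0+\hat m_1)\le\frac12x_1^s$. This proves \eqref{super}.

\step3 By \eqref{Vrec}--\eqref{super} and independence,
\[
\E[\hat V_{l+1}^\eta G(U_{l+1})]\le L^{-1}(1+a_l+C\eps a_l+C\cE_l)\,\E[\hat V_l^\eta G(U_l)].
\]
With \eqref{sums} we get $\E[V_k^\eta G(Y)]\le C'L^{-k}e^{(1+C\eps)\Sigma_k}$, uniformly in $o$. Since $V_k/Y\le(V_k/Y)^\eta$, we have $(V_k/Y)\psi(Y)X^s\le CV_k^\eta G(Y)$. Summing over the $n_0L^k$ choices of $o$ and using Proposition~\ref{P:flow} proves \eqref{Nup}. \qed

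\subsection{Proof of the lower bound}

Let $h=h_c$ and take $o$ in the middle third of $I$. Then $L_\pm\ge L/4$ at every step. Put $s=1+\eps'$ and
\[
Q_l=\frac{V_l}{\hat U_l}\,V_l^\gamma\,(\log V_l-x_1)_+^s.
\]
Condition on the monomers in $J_l$, and suppose that $z=\log V_l-x_1>0$. By \eqref{Vrec}, \eqref{Urec} and $\hat U_l\ge V_l$,
\begin{equation}\label{sub}
\E[Q_{l+1}\mid J_l]\ge\frac1L\,\frac{V_l^{1+\gamma}}{\hat U_l}\,\frac{\underline\lambda\big((z-\alpha\tau+y)_+^s\big)}{1+C_Le^{-x_1-z}}.
\end{equation}
Convexity gives
\[
(z-\alpha\tau+y)_+^s\ge z^s+sz^{s-1}(y-\alpha\tau)+c\eps'z^{s-1}(y-\alpha\tau-z)_+.
\]
Lemma~\ref{L:attach} shows that $|\underline\lambda(1)-1-a|\le C\cE$, that $\underline\lambda(y)\ge2\tau m_1-C$, and that
\[
\underline\lambda\big((y-\alpha\tau-z)_+\big)\ge2\tau m_1-(\alpha\tau+z)a-C.
\]
Therefore
\[
\underline\lambda\big((z-\alpha\tau+y)_+^s\big)\ge z^s\big(1+a-c\eps'a-C\cE\big)+z^{s-1}\big(s\tau D+2c\eps'\tau m_1-C\big).
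\]
The last bracket is at least $1$ if $C_1$ is large. Since $ze^{-z}\le1$, the term $z^{s-1}$ compensates for the last denominator in \eqref{sub} when $x_1$ is large. Thus
\[
\E Q_{l+1}\ge L^{-1}(1+a_l-C\eps a_l-C\cE_l)\,\E Q_l.
\]

By \eqref{qq}, $\P(S_1>c)>0$ for some $c>0$. With positive probability, one negative excursion across the block containing $o$ therefore gives $V_0\ge cn_0^{-2\alpha}e^{cn_0}>e^{x_1+1}$, provided $n_0$ is large. Hence $\E Q_0\ge c'$, and so $\E Q_k\ge c'L^{-k}e^{(1-C\eps)\Sigma_k}$. Finally,
\[
Q_k\le C\,(V_k/Y)\,\psi(Y)X^s\,1_{\{Y\ge1\}}.
\]
Summing over $o$ and using Proposition~\ref{P:flow} proves \eqref{Nlow}. \qed

\section{Proof of Theorem~\ref{T3}}\label{S6}

Let $k$ be large. Let $\delta_k\le\delta_0$ be the largest $\delta$ such that $(k,h_c-\delta)$ is admissible. By monotonicity, $(k,h)$ is admissible for all $h\in[h_c-\delta_k,h_c]$.

\step1 We first show that
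\begin{equation}\label{deltak}
\delta_k\ge c'k^{-2-C\eps}.
\end{equation}
If $\delta_k<\delta_0$, then $D_l(h_c-\delta_k)=\eps$ for some $l\le k$. By Lemma~\ref{L:crit}, $m_1(l)$ increases by at least $\eps/4$ as $h$ decreases from $h_c$ to $h_c-\delta_k$. Let $R=k^{1+C\eps}$, with $C$ so large that Proposition~\ref{P:flow} gives
\[
m_1(l)-\mu_l(x\wedge R)\le m_3(l)/R^2\le\eps/8
\]
on this interval of $h$. Then $\mu_l(x\wedge R)$ increases by at least $\eps/8$.

The function $f=x\wedge R$ is in $\cF$, so $0\le y\phi_f'(y)\le\eta\phi_f(y)$. By \eqref{deriv} and \eqref{Nup} at scale $l$,
\[
|\partial_h\mu_l(x\wedge R)|\le2\beta R^{\eps'}\,\E\big[\cN\psi(Y)X^{1-\eps'}\big]\le C'k^{2+C\eps}.
\]
This proves \eqref{deltak}.

By \eqref{gup2} and Proposition~\ref{P:flow}, $g(h_c-\delta_k)\le CL^{-k}$. Together with \eqref{deltak}, this gives
\begin{equation}\label{final1}
g(h_c-\delta)\le\exp\big(-\delta^{-1/2+C\eps}\big)\qquad\text{for all small }\delta.
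\end{equation}

\step2 For the lower bound we look for an event, at $h=h_c$ and scale $k$, on which $\cN$ is large and $Y$ is not too large. Let $\Q$ be the probability measure with density $\psi(Y)X/m_1$ with respect to $\P$. By Proposition~\ref{P:flow} and \eqref{Nlow},
\[
\E_\Q X^2\le C'k^{2+C\eps},\qquad\E_\Q\big[\cN X^{\eps'};Y\ge1\big]\ge c'k^{2-C\eps}.
\]
Since $\psi(y)X(y)/y^\gamma$ increases, \eqref{deriv} gives
\[
\E_\Q e^{2\beta\gamma\delta_k\cN}\le\frac{m_1(k)|_{h=h_c-\delta_k}}{m_1(k)|_{h=h_c}}\le2.
\]
By \eqref{deltak}, the $L^4(\Q)$-norm of $\cN$ is at most $C'k^{2+C\eps}$. Hence $\cN X^{\eps'}$ obeys the same bound in $L^2(\Q)$.

For a large constant $C_2$, let
\[
A=\big\{Y\ge1,\ \ \cN\ge k^{2-C_2\eps},\ \ X\le k^{1+C_2\eps}\big\}.
\]
The event $\{\cN<k^{2-C_2\eps}\}$ contributes at most $C'k^{2+(C-C_2)\eps}$ to $\E_\Q[\cN X^{\eps'}]$. By the Cauchy--Schwarz and Markov inequalities, so does the event $\{X>k^{1+C_2\eps}\}$. Here $C$ does not depend on $C_2$. If $C_2$ is large, then $A$ therefore contributes at least $c'k^{2-C\eps}$. Cauchy--Schwarz now gives $\Q(A)\ge c'k^{-C\eps}\ge k^{-1}$.

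\step3 There is an integer $0\le j\le k^{1+C_2\eps}$ such that $A_j=A\cap\{j\le\log Y<j+1\}$ has $\Q(A_j)\ge k^{-3}$. The density of $\Q$ is at most $Ck^2e^{\gamma j}$ on $A_j$, so
\[
\P(A_j)\ge\pi:=ck^{-5}e^{-\gamma j}.
\]
Let $\delta\ge k^{-2+(C_2+1)\eps}$. By \eqref{deriv}, $\log Y(h_c-\delta)\ge j+2\beta k^\eps$ on $A_j$. Apply Lemma~\ref{L:rare} with $\alpha'=\alpha$, $n=n_k$ and $\bar Z_n=\kappa^{-1}n^\alpha Y$. The terms $j$ and $\alpha\log n$ cancel, and we get
\[
g(h_c-\delta)\ge\frac\pi{n_k}\big[2\beta k^\eps-5\alpha\log k-C\big]\ge\exp\big(-k^{1+C\eps}\big).
\]
Given a small $\delta$, take the smallest $k$ allowed. This yields $g(h_c-\delta)\ge\exp(-\delta^{-1/2-C\eps})$. The constant $C$ here and in \eqref{final1} does not depend on $\eps$, so Theorem~\ref{T3} follows by letting $\eps\downarrow0$. \qed

\appendix

\section{Proof of Proposition~\ref{P:step}}\label{AA}

\step1 Cut $(0,Ln]$ into blocks $b=1,\dots,L$, with i.i.d.\ variables $(Y_b,\hat Y_b)$. Write $Y^+=\sum_BY_B^+$ and $\hat Y^+=\sum_B\hat Y_B^+$, where $B\ne\emptyset$ is the set of active blocks. From \eqref{short} and \eqref{long},
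\begin{align*}
&Y^+_{\{b\}}=L^{-\alpha}Y_b,\qquad c_L\prod_{b\in B}Y_b\le Y_B^+\le\hat Y_B^+\le C_L\prod_{b\in B}\hat Y_b,\\
&Y^+_{\{b,b+d\}}\ge e^{-C/d}(Ld)^{-\alpha}Y_bY_{b+d}\qquad(d\ge1),\\
&Y^+_{\{b,b+d\}}\le e^{C/d}(Ld)^{-\alpha}Y_bY_{b+d}\qquad(d\ge2),\qquad
Y^+_{\{b,b+1\}}\le CL^{-\alpha}\hat Y_b\hat Y_{b+1}.
\end{align*}
Also, with $R_b=(L/\min(b,L+1-b))^{\alpha/2}$, we have $\hat Y^+_{\{b\}}\le CL^{-\alpha}R_bY_b$ for $1<b<L$. For $b\in\{1,L\}$ the same holds with $\hat Y_b$ in place of $Y_b$.

We use that $\Gamma_f(ty)\le Ct^{-\zeta}\Gamma_f(y)$ for $t\le1$, and that $f(x_1+\dots+x_r)\le r^3\sum_if(x_i)$. Suppose that $Y^+\ge t\prod_{b\in B}(1\vee Y_b)$ whenever $Y_b>1$ for some $b\in B$. Since $\Gamma_f$ is non-increasing, independence then gives
\begin{equation}\label{product}
\E\Big[\Gamma_f(Y^+)\prod_{b\in B}\hat Y_b^\eta\Big]\le C^{|B|}\,t^{-\zeta}\,\hat m_0^{|B|-1}\hat\mu(f).
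\end{equation}
We can always take $t=c_L$. For an adjacent pair we can take $t=cL^{-\alpha}$.

\step2 We have $(\hat Y^+)^\eta\le\sum_B(\hat Y_B^+)^\eta$. For $B=\{b\}$, use $\Gamma_f(Y^+)\le CL^{\alpha\zeta}\Gamma_f(Y_b)$. The blocks $1<b<L$ contribute at most $CL^{-1}\sum_bR_b^\eta\,\mu(f)\le C\mu(f)$ to $\hat\mu^+(f)$, because $\alpha\eta<2$. The two outer blocks contribute at most $CL^{\alpha\eta/2-1}\hat\mu(f)$. By \eqref{product}, the other sets contribute at most $C_L\hat m_0\hat\mu(f)$. This proves (i).

\step3 Put $T_1=L\,\E\phi_f(L^{-\alpha}Y)$ and $T_2=\iint f(x+y)\mu(dx)\mu(dy)\le16\,m_0\mu(f)$. We show that
\begin{equation}\label{Aup}
\mu^+(f)\le T_1+\tau T_2+C\cE\hat\mu(f).
\end{equation}
Start from $\phi_f(Y^+)\le\sum_B(Y_B^+)^\eta\,\Gamma_f(Y^+)$, and note that each term is at most $\phi_f(Y_B^+)$. Singletons contribute at most $T_1$. By \eqref{product}, sets with $|B|\ge3$ contribute at most $C_L\hat m_0^2\hat\mu(f)$. Adjacent pairs contribute at most $CL^{1-\alpha\eta+\alpha\zeta}\hat m_0\hat\mu(f)=C\hat m_0\hat\mu(f)$.

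Now take a pair at distance $d\ge2$, with values $y$ and $y'$. If $y'\le1$, its term is at most $C_L(y')^\eta\phi_f(y)$, and symmetrically if $y\le1$. These cases contribute at most $C_Lv\mu(f)$. If $y,y'>1$, the term is at most
\[
e^{C/d}(Ld)^{-1}(yy')^\gamma f\big(X(y)+X(y')\big).
\]
Replacing $(yy')^\gamma$ by $\psi(y)\psi(y')$ changes this by at most $C(\phi_f(y)+\phi_f(y'))$, which again costs $C_Lv\mu(f)$. Finally, $\sum_d(L-d)(Ld)^{-1}e^{C/d}\le\tau+C$. This proves \eqref{Aup}. With $f=1$, \eqref{Aup} and \eqref{psi} give (ii).

\step4 Let $f$ be as in (iii). We show that
\begin{equation}\label{Alow}
\mu^+(f)\ge T_1+\tau T_2-C\cE\big(\mu(f)+f(x_0)\big)-C_Lm_0\mu(f').
\end{equation}
Consider the disjoint events on which the set $B=\{b\colon Y_b>1\}$ is a given singleton or a given pair. On such an event use $Y^+\ge Y_B^+$. The blocks outside $B$ all have $Y_b\le1$ with probability at least $1-Lv$. So the singletons contribute at least $T_1-C_Lv(\mu(f)+f(x_0))$.

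For a pair at distance $d$ with values $y,y'>1$, put $t=e^{-C/d}(Ld)^{-\alpha}$ and $x=X(y)+X(y')$. Then
\[
\psi(tyy')\ge t^\gamma\psi(y)\psi(y')-1,\qquad f(x)\ge f(X(tyy'))\ge f(x)-C_Lf'(x).
\]
The term $-1$ costs at most $C_Lv\mu(f)$ in total. So do the factor $1-Lv$ and the restriction to $y,y'>1$. Since $f'\asymp f(x)/x$, we have $f'(x)\le C(f'(X(y))+f'(X(y')))$. So the term with $f'$ costs at most $C_Lm_0\mu(f')$. Finally, $\sum_d(L-d)t^\gamma\ge\tau-C$. This proves \eqref{Alow}.

\step5 It remains to evaluate $T_1$. For any given $C_L$, we have $C_L(1\wedge y^\eta)X(y)^3\le\psi(y)$ when $y$ is large. Hence, if the constant in $\cE$ is large enough,
\begin{equation}\label{vX}
C_L\,\E\big[(1\wedge Y^\eta)X^3\big]\le\cE.
\end{equation}
Since $f(x)\le f(x_0)x^3$, \eqref{psi} and \eqref{vX} give
\[
T_1=\E\big[\psi(Y)f(X-\alpha\tau);Y\ge L^\alpha\big]+O\big(\cE f(x_0)\big).
\]
The event $\{Y<L^\alpha\}$ contributes $O(\cE f(x_0))$ to $\mu(f)$ and to $\tau\mu(f')$. On its complement, $f(X-\alpha\tau)-f(X)+\alpha\tau f'(X)$ is non-negative, and it is at most $C_Lf''(X)$ if $f''$ is non-decreasing. With \eqref{Aup} and \eqref{Alow}, this proves (iii). \qed

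\section{Proof of Lemma~\ref{L:attach}}\label{AB}

Write $\Delta(f)=\cE f(0)+\Lip(f)$. Since $f(x)\le f(0)+\Lip(f)x$, we have $\hat\mu(f)\le C\Delta(f)$.

\step1 For (i), put $\Gamma(y)=y^{-\zeta}f(\log y)$, which is non-increasing on $[1,\infty)$. Then
\[
\overline\lambda(f)=\E[\Xi^\eta\Gamma(\uXi)]\le f(0)+\sum_{B\ne\emptyset}\E[\Xi_B^\eta\,\Gamma(\uXi)].
\]
For $t\le1\le y$ we have $\Gamma(1\vee ty)\le(ty)^{-\zeta}f(\log y)$.

Let $b$ be regular. If $Y_b>1$, its term is at most $e^{C/d}d^{-1}(\psi(Y_b)+1)f(X(Y_b))$. If $Y_b\le1$, it is at most $CY_b^\eta f(0)$. Summing over both sides of $J_l$ and using \eqref{vX}, we see that the regular blocks contribute at most $2\tau\mu(f)+C\Delta(f)$.

Any other block contributes at most $Cd^{-1}R_b^\eta\,\hat\mu(f)$, and $\sum d^{-1}R_b^\eta\le C$ over these blocks because $\alpha\eta<2$. As in \eqref{product}, the sets with $|B|\ge2$ contribute at most
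\[
C_L\big(\hat m_0^2f(0)+\hat m_0\hat m_1\Lip(f)\big)\le C\Delta(f).
\]
This proves (i).

\step2 For (ii), consider the intermediate measure $\lambda(f)=\E[\uXi^\gamma f(\log\uXi)]$. The event that no block has $Y_b>1$ contributes at least $(1-4Lv)f(0)$. The event that $b$ is the only such block contributes at least
\[
(1-4Lv)\,e^{-C/d}d^{-1}\,\E\big[\psi(Y)\big(f(X)-C_L\Lip(f)\big);Y>1\big].
\]
Summing over $d\le L/4$ on both sides gives
\begin{equation}\label{mid}
\lambda(f)\ge f(0)+2\tau\mu(f)-C\Delta(f).
\end{equation}

The measure $\overline\lambda-\lambda$ is non-negative. Apply (i) and \eqref{mid} to the functions $1$ and $y+1/\zeta$. This shows that $\overline\lambda-\lambda$ has mass at most $C\cE$ and first moment at most $C$. Hence $(\overline\lambda-\lambda)(f)\le C\Delta(f)$. Finally, $1/r\ge1-(r^\eta-1)/\eta$ for $r\ge1$, so
\[
\underline\lambda(f)\ge\lambda(f)-\eta^{-1}(\overline\lambda-\lambda)(f).
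\]
Together with \eqref{mid}, this proves (ii). \qed

\end{document}
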